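\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\title[Universality of the blow-up profile with a critical gradient term]{Classification and universality of blow-up profiles for the nonlinear heat equation with a critical gradient term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
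We study the nonnegative solutions of $\partial_tu=\Delta u+\mu|\nabla u|^q+u^p$ in $\R^N$, with $\mu>0$, $p>1$ and $q=2p/(p+1)$. For $p>3$, Tayachi and Zaag constructed a stable solution which blows up with a new profile. We prove that this profile is universal. If $(N-2)p\le N+2$, it is the profile of every nonconstant, radially nonincreasing solution which blows up. For all $N$, $p$ and $\mu$, and without symmetry, it occurs for an open and dense set among the decaying initial data which lead to blow-up. We also determine the blow-up rate and classify the profiles of all solutions when $N=1$, when $p<1+4/N$, when $p$ is Sobolev subcritical and $\mu$ is small, and when $p$ is arbitrary and $\mu$ exceeds an explicit constant. No Lyapunov functional is available. We replace it by a rigidity theorem for ancient solutions, which rests on the convexity of the nonlinearity.
\end{abstract}

\maketitle

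\section{Introduction and statement of the results}

This paper deals with the Cauchy problem
\begin{equation}\label{eq}
\partial_tu=\Delta u+\mu|\nabla u|^q+u^p,\qquad u(\cdot,0)=u_0\in W^{1,\infty}(\R^N),\quad u_0\ge0,
\end{equation}
under the standing assumption
\[
N\ge1,\qquad \mu>0,\qquad p>1,\qquad q=\frac{2p}{p+1}.
\]
All solutions are classical and nonnegative. We write $T=T(u_0)\le\infty$ for the maximal existence time. If $T<\infty$, then $\|u(t)\|_\infty\to\infty$ as $t\to T$, and $a$ is called a blow-up point if $u$ is unbounded near $(a,T)$. We use throughout the constants
\[
\alpha=\frac1{p-1},\qquad \beta=\frac{p+1}{2(p-1)}=\alpha+\frac12=\frac1{2(q-1)},\qquad \kappa=\alpha^\alpha .
\]
The equation goes back to Chipot and Weissler \cite{CW}, who took $\mu<0$. The above value of $q$ is the one for which the gradient term scales like the other terms.

When $\mu=0$ and $(N-2)p<N+2$, there is a theory of general blowing-up solutions (see \cite{QS}). They behave like the solution $\kappa(T-t)^{-\alpha}$ of the ODE \cite{GK}, their profiles are classified \cite{HV1,FK,FL,V}, and ancient solutions do not depend on $x$ \cite{MZ98,Q}. One profile is stable \cite{MZ97,FMZ} and describes the radially decreasing solutions (see \cite{S}). Herrero and Vel\'azquez \cite{HV2} proved that it is generic; according to \cite{DGZ}, their proof was published only for $N=1$. This theory starts from the Lyapunov functional of Giga and Kohn.

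For $\mu>0$ that functional is lost. Tayachi and Zaag \cite{TZ} discovered that the gradient term changes the profile. For $p>3$ they constructed a stable solution with the following behavior, where
\begin{equation}\label{bk}
b_k=\frac12(p-1)^{\frac{p-2}{p-1}}\left(\frac{(4\pi)^{k/2}(p+1)^2k}{\mu p\int_{\R^k}|y|^qe^{-|y|^2/4}dy}\right)^{\frac{p+1}{p-1}},\qquad 1\le k\le N .
\end{equation}

\begin{defi}\label{defTZ}
A solution has the \emph{Tayachi--Zaag profile} at $a$ if $T<\infty$, if $a$ is its only blow-up point, if
\begin{equation}\label{TZ1}
\Big\|(T-t)^\alpha u(a+y\sqrt{T-t},t)-\Big(p-1+\frac{b_N|y|^2}{|\log(T-t)|^{2\beta}}\Big)^{-\alpha}\Big\|_{W^{1,\infty}(\R^N)}\to0\quad\text{as }t\to T,
\end{equation}
and if $u(t)\to u^*$ in $C^1_{loc}(\R^N\setminus\{a\})$, with
\begin{equation}\label{TZ2}
u^*(x)\sim\left(\frac{b_N|x-a|^2}{(2|\log|x-a||)^{2\beta}}\right)^{-\alpha}\quad\text{as }x\to a .
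\end{equation}
\end{defi}

The construction in \cite{TZ} describes a neighborhood of specially prepared data. For general data, Liang and Zhang \cite{LZ} (see also \cite{Li}) proved that $u\le C(T-t)^{-\alpha}$ when $(N-1)^2p<N(N+2)$ and $\mu$ is small. We know of no result on the profile of a general solution, even for $N=1$. Our aim is to show that the profile of \cite{TZ} is the normal way for \eqref{eq} to blow up, and to list the other possibilities. Let
\[
\mu_1=2\left(\frac{N(p+1)^2}{2(p-1)}\right)^{\frac p{p+1}} .
\]

\begin{theorem}[Universality of the profile]\label{th1}
Assume that $(N-2)p\le N+2$, or that $\mu>\mu_1$. Let $u_0$ be radial, nonincreasing and nonconstant, with $T<\infty$. Then $u$ has the Tayachi--Zaag profile at the origin.
\end{theorem}

This is a consequence of the following description of general solutions.

\begin{theorem}[Blow-up rate and classification of the profiles]\label{th2}
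Let $u_0$ be nonconstant, with $T<\infty$. Assume one of the following:
\begin{itemize}
\item[(H1)] $N=1$;
\item[(H2)] $(N-2)p\le N+2$ and $u_0$ is radial;
\item[(H3)] $N(p-1)<\max(4,\,6-3/p)$;
\item[(H4)] $\mu>\mu_1$;
\item[(H5)] $(N-2)p<N+2$ and $\mu<\mu_0$, for a suitable $\mu_0(N,p)>0$;
\item[(H6)] $T((1+h)u_0)\ge T-Ch$ for some $C>0$ and all small $h>0$.
\end{itemize}
Then, as $t\to T$,
\begin{equation}\label{rate}
(T-t)^\alpha\|u(t)\|_\infty\to\kappa,\qquad (T-t)^\beta\|\nabla u(t)\|_\infty\to0 .
\end{equation}
Moreover, at each blow-up point $a$, one of the following holds, locally uniformly in $z\in\R^N$.
\begin{itemize}
\item[(i)] For some $k\in\{1,\dots,N\}$, after a rotation of the coordinates,
\[
(T-t)^\alpha u\big(a+z\sqrt{T-t}\,|\log(T-t)|^\beta,t\big)\to\big(p-1+b_k(z_1^2+\dots+z_k^2)\big)^{-\alpha}.
\]
\item[(ii)] For some even $m\ge4$ and some nonzero homogeneous polynomial $\Theta\ge0$ of degree $m$,
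\[
(T-t)^\alpha u\big(a+z(T-t)^{1/m},t\big)\to\big(p-1+\Theta(z)\big)^{-\alpha}.
\]
\end{itemize}
In case {\rm(i)} with $k=N$, the blow-up point $a$ is isolated and \eqref{TZ2} holds.
\end{theorem}

\begin{rem}
For any $N$, $p$, $\mu$ and $u_0$, hypothesis (H6) holds for almost every multiple $\lambda u_0$ which blows up, because $\lambda\mapsto T(\lambda u_0)$ is monotone.
\end{rem}

\begin{rem}
Two features have no counterpart for $\mu=0$. First, the constant in (i) depends on $k$, whereas for $\mu=0$ it always equals $(p-1)^2/4p$. Second, (H4) allows every supercritical $p$. Thus a large gradient term rules out the type II solutions and the nonconstant self-similar profiles which exist for $\mu=0$ in parts of that range (see \cite{QS}).
\end{rem}

The next result has no restriction on the parameters. Let $\cX$ be the set of nonnegative $u_0\in W^{1,\infty}(\R^N)$ which tend to $0$ at infinity, with the $W^{1,\infty}$ distance. Let $\cS$ be the set of $u_0\in\cX$ whose solution has the Tayachi--Zaag profile at some point.

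\begin{theorem}[Genericity and stability of the profile]\label{th3}
For all $N\ge1$, $p>1$ and $\mu>0$, the set $\cS$ is open in $\cX$ and dense in $\{u_0\in\cX:\ T(u_0)<\infty\}$.
\end{theorem}

Along the way, we extend to \eqref{eq} the Liouville theorems of \cite{MZ98,Q}.

\begin{theorem}[A Liouville theorem]\label{th4}
Assume {\rm(H3)}, {\rm(H4)} or {\rm(H5)}. Then every solution in $\R^N\times(-\infty,0)$ is either $0$ or $\kappa(T_0-t)^{-\alpha}$ for some $T_0\ge0$.
\end{theorem}

\begin{rem}
Unlike \cite{TZ}, we give no rate in \eqref{TZ1}, and we do not treat sign-changing solutions. We expect \eqref{rate} to hold for all solutions when $(N-2)p\le N+2$. We do not prove this for nonradial solutions when $N\ge2$, (H3) fails and $\mu$ is intermediate, nor for $p=\frac{N+2}{N-2}$ and $\mu\le\mu_1$. In these cases we only have (H6) and Theorem \ref{th3}.
\end{rem}

The proofs have four ingredients.
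\begin{itemize}
\item[-] The energy is replaced by Proposition \ref{rigid}: an ancient solution with the ODE bound is constant in space as soon as its linearized equation has a suitable positive solution. We show that such a solution is convex, by comparing its second derivatives with the positive solution. The model for this argument is White's proof that blow-up limits of mean convex mean curvature flow are convex \cite{W}.
\item[-] The positive solution is usually $\partial_tu$. Under (H1) and (H2), its sign comes from counting intersections with steady states, an idea of Galaktionov and Posashkov \cite{GP}. Under (H3), it comes from a Li--Yau inequality of the kind known for $\mu=0$ \cite{CCM,CDM}. Under (H4), it comes from a one-sided estimate reminiscent of the viscous Hamilton--Jacobi equation \cite{BKL}. Under (H6), we use instead the derivative of the solution with respect to its data.
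\item[-] The classification follows the scheme of \cite{HV1,FK,FL,V}, with the Dirichlet quotient of \cite{Gh} and a change of center as in \cite{V,MZ22}. The new point is that the null modes obey a nonsmooth system in which all the directions are coupled. We integrate it thanks to a convex potential.
\item[-] For the density of $\cS$, we show that $u_0\in\cS$ whenever the blow-up time can be touched from below by a paraboloid at $u_0>0$. Openness is derived from rigidity, in the spirit of \cite{FMZ}.
\end{itemize}

Section \ref{secform} derives the list of profiles formally, and Section \ref{secpre} sets up the problem. The blow-up rate and Theorem \ref{th4} are proved in Section \ref{secode}, and the profiles are classified in Section \ref{secclass}. Section \ref{secsing} completes the proofs of Theorems \ref{th1} and \ref{th2}. Theorem \ref{th3} is proved in Section \ref{secgen}. An appendix treats the radial steady states.

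\section{A formal approach}\label{secform}

We explain here where case (i) of Theorem \ref{th2} comes from. The notation and the identities of this section are also used in the proofs. For $a\in\R^N$, let
\[
w_a(y,s)=(T-t)^\alpha u(x,t),\qquad y=\frac{x-a}{\sqrt{T-t}},\qquad s=-\log(T-t).
\]
With $\cA=\Delta-\frac12y\cdot\nabla$ and $\cL=\cA+1$, the functions $w=w_a$ and $v=v_a=w_a-\kappa$ solve
\begin{gather}
\partial_sw=\cA w-\alpha w+w^p+\mu|\nabla w|^q,\label{eqw}\\
\partial_sv=\cL v+R,\qquad R=\mu|\nabla v|^q+(\kappa+v)^p-\kappa^p-p\kappa^{p-1}v.\label{eqv}
\end{gather}
If $w$ is bounded, then $R=\mu|\nabla v|^q+O(v^2)$.

Let $\rho(y)=(4\pi)^{-N/2}e^{-|y|^2/4}$. We write $\|\cdot\|$ for the norm of $L^2_\rho$ and $\|\cdot\|_1$ for that of $H^1_\rho$. The operator $-\cA$ is self-adjoint in $L^2_\rho$, with spectrum $\{m/2:\ m\in\N\}$. The eigenspace $E_m$ is spanned by the rescaled Hermite polynomials of degree $m$, and $\pi_m$ denotes the projector on it. The null mode of $v$ is
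\[
\pi_2v=2\tr B-y\cdot By,\qquad B(s)=-\frac12\int v\,D^2\rho\,dy .
\]
Suppose that $v\approx\pi_2v$. Since $q<2$, we have $R\approx\mu|2By|^q$, and so
\begin{equation}\label{defF}
B'\approx-\cF(B),\qquad \cF(B)=\mu2^{q-1}\int|By|^qD^2\rho\,dy .
\end{equation}
Let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues of $B$. In any orthonormal eigenbasis of $B$, parity and one integration by parts give
\begin{equation}\label{Phi}
\cF(B)=\operatorname{diag}\big(\lambda_i\partial_i\Phi(\lambda)\big),\qquad \Phi(\lambda)=\mu2^{q-2}\int\Big(\sum_j\lambda_j^2y_j^2\Big)^{q/2}\rho\,dy .
\end{equation}
The function $\Phi$ is $C^1$, strictly convex, symmetric, even in each variable and homogeneous of degree $q$. In particular $\cF(B)\ge0$, and $\tr\cF(B)=q\Phi(\lambda)\asymp|B|^q$.

Since $2\beta q=2\beta+1$, the solutions of $B'=-\cF(B)$ of the form $s^{-2\beta}\operatorname{diag}(\lambda)$ are given by
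\begin{equation}\label{equil}
\lambda_i\,\partial_i\Psi(\lambda)=0\quad(1\le i\le N),\qquad \Psi(\lambda)=\Phi(\lambda)-2\beta\sum_j\lambda_j .
\end{equation}
Suppose that $\lambda_1\ge\dots\ge\lambda_k>0$ and that the other coordinates vanish. Then $\lambda$ is the unique critical point of the strictly convex, symmetric function $\Psi|_{\R^k}$. Hence $\lambda_1=\dots=\lambda_k=\gamma_k$, where
\begin{equation}\label{gammak}
\mu q2^{q-2}\gamma_k^{q-1}\int(y_1^2+\dots+y_k^2)^{q/2}\rho\,dy=2\beta k .
\end{equation}
This gives $\gamma_k=\kappa b_k/(p-1)^2$, with $b_k$ as in \eqref{bk}. The resulting expansion of $w$ matches that of $(p-1+b_ks^{-2\beta}\sum_{i\le k}y_i^2)^{-\alpha}$ for $1\ll|y|\ll s^\beta$.

\section{Formulation of the problem}\label{secpre}

We use the comparison principle, the continuous dependence on $u_0$ in $W^{1,\infty}$, and the resulting lower semicontinuity of $T$. By comparison, $\|u(t)\|_\infty\ge\kappa(T-t)^{-\alpha}$, and $u(t)\in\cX$ if $u_0\in\cX$. We also use the following interior estimate.
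\begin{itemize}
\item[(R)] A bound on a solution $u$ in a parabolic cylinder gives bounds on $u$, $\nabla u$ and $\partial_tu$ in $C^{2+\theta,1+\theta/2}$, for some $\theta>0$, in any smaller cylinder with the same top time. The bounds are uniform for bounded $\mu\ge0$.
\end{itemize}
Indeed, $\nabla u$ is bounded by \cite[Chapter V, \S3]{LSU}, because $q\le2$. The rest follows from linear estimates applied to $u$ and to its difference quotients.

The linearized operator around $u$ is
\[
P=P_0-pu^{p-1},\qquad P_0=\partial_t-\Delta-\mu q|\nabla u|^{q-2}\nabla u\cdot\nabla .
\]
We have $P\partial_tu=P\partial_iu=0$ and, as in \cite{FM},
\begin{equation}\label{Pup}
P(u^p)=-p(p-1)u^{p-2}|\nabla u|^2-\mu p(q-1)u^{p-1}|\nabla u|^q\le0 .
\end{equation}

For $g\in W^{1,\infty}$ with $g\ge-1$, let $u^g$ be the solution with data $(1+g)u_0$, and let $z_g$ solve $Pz_g=0$, $z_g(0)=gu_0$. By convexity $P(u^g-u)\ge0$, so $u^g\ge u+z_g$. By Jensen's inequality, $F(t')=e^{(t+\tau-t')\Delta}u^g(t')(x)$ satisfies $F'\ge F^p$ for $t\le t'<t+\tau$, as long as $u^g$ exists. Therefore
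\begin{equation}\label{jensen}
e^{\tau\Delta}(u+z_g)(t)\le\kappa\tau^{-\alpha}\qquad\text{if } t<T\text{ and } t<t+\tau\le T((1+g)u_0).
\end{equation}

Let $T<\infty$. The quantities $\|w_a(s)\|_\infty$ and $\|\nabla w_a(s)\|_\infty$ do not depend on $a$. We say that $u$ is of \emph{type I} if the first is bounded, and of \emph{ODE type} if in addition the second tends to $0$. To study these properties we use the rescaled solutions
\begin{equation}\label{resc}
u_n(x,t)=\lambda_n^\alpha\,u(x_n+\sqrt{\lambda_n}\,x,\ t_n+\lambda_nt),
\end{equation}
and we set $Q=\R^N\times(-\infty,0)$.

\begin{lem}[Rescaled limits]\label{limits}
{\rm(i)} If $u$ is not of type I, there are $x_n$, $t_n\to T$ and $\lambda_n=o(T-t_n)$ such that $u_n$ converges to a bounded solution $\bar u$ in $\R^N\times\R$ with $\bar u(0,0)>0$.

{\rm(ii)} If $u$ is of type I, $t_n=T$ and $\lambda_n\to0$, a subsequence of $u_n$ converges to a solution $\bar u\le C|t|^{-\alpha}$ in $Q$, called a blow-up limit. If all blow-up limits are independent of $x$, then $u$ is of ODE type.
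\end{lem}

\begin{proof}
(i) Let $t_n$ be the first time at which $\|u\|_\infty^{p-1}=2^n$. If $2^n(t_{n+1}-t_n)$ were bounded, then $T-t_n\le C2^{-n}$ and $u$ would be of type I. Take a subsequence along which it tends to infinity, $\lambda_n=2^{-n}$, and $x_n$ with $u(x_n,t_n)\ge\frac12\|u(t_n)\|_\infty$. Then apply (R). Item (ii) follows directly from (R).
\end{proof}

\section{The blow-up rate and the Liouville theorem}\label{secode}

In this section we prove Theorem \ref{th4}, and we show that each of (H1)--(H6) implies that $u$ is of ODE type.

\subsection{Proof assuming technical results}

We need three propositions, which are proved in Subsection \ref{subtech}. The first holds for all $N$, $p$ and $\mu$.

\begin{prop}[Rigidity of ancient solutions]\label{rigid}
Let $u\le C|t|^{-\alpha}$ be a solution in $Q$, and let $\Omega=\{(x,t)\in Q:\ u\ge\frac\kappa2|t|^{-\alpha}\}$. Assume that $Pz=0$ has a solution in $Q$ such that, for some $c>0$,
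\begin{equation}\label{hypz}
|z|\le C|t|^{-p\alpha}\ \text{ in }Q,\qquad z\ge c|t|^{-p\alpha}\ \text{ in }\Omega .
\end{equation}
Then $u$ is independent of $x$. Such a $z$ exists whenever $\partial_tu\ge0$.
\end{prop}

\begin{prop}[Monotonicity of ancient solutions]\label{liyau}
Assume {\rm(H3)} or {\rm(H4)}. Every bounded solution in $\R^N\times(-\infty,t_1]$ satisfies $\partial_tu\ge0$, with strict inequality wherever $\nabla u\ne0$.
\end{prop}

\begin{prop}[Monotonicity of large solutions]\label{sturm}
Assume {\rm(H1)} or {\rm(H2)}. Then there is $K$ such that $\partial_tu\ge0$ wherever $u\ge K$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{th4}]
The doubling lemma \cite[Lemma 5.1]{PQS} and (R) have the following standard consequence (see also \cite{LZ}). If a sequence of solutions in $Q$, with convergent parameters $\mu$, satisfies $\sup_Q|t|^\alpha u\to\infty$, then suitable rescalings converge to a bounded nonzero solution in $\R^N\times\R$.

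Assume (H3) or (H4). By Proposition \ref{liyau}, a bounded nonzero solution in $\R^N\times\R$ would increase to a nonzero bounded steady state. By the same proposition this steady state would be constant, which is impossible. So every solution in $Q$ satisfies $u\le C|t|^{-\alpha}$. It satisfies $\partial_tu\ge0$ by Proposition \ref{liyau}, and it is independent of $x$ by Proposition \ref{rigid}.

Assume now $(N-2)p<N+2$. For $\mu=0$, there is no nonzero solution in $\R^N\times\R$ \cite{Q}, and the solutions in $Q$ with $u\le C|t|^{-\alpha}$ are independent of $x$ \cite{MZ98}. By the first fact, all solutions in $Q$ with small $\mu$ satisfy $u\le C|t|^{-\alpha}$ with the same $C$. We claim that $\partial_tu\ge\frac12u^p$ in $\Omega$ if $\mu$ is small enough. Otherwise we rescale the points of failure to $(0,-1)$ and let $\mu\to0$, and the limit contradicts the second fact. This defines $\mu_0$, and Proposition \ref{rigid} applies with $z=\partial_tu$.
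\end{proof}

\begin{prop}[ODE behavior]\label{odetype}
If $T<\infty$ and one of {\rm(H1)--(H6)} holds, then $u$ is of ODE type.
\end{prop}

\begin{proof}
Under (H3), (H4) or (H5), this follows from Theorem \ref{th4} and Lemma \ref{limits}.

Assume (H1) or (H2). By Proposition \ref{sturm}, all the limits in Lemma \ref{limits} satisfy $\partial_t\bar u\ge0$. Each of them is radial about some point or depends on a single space variable. In case (i) of the lemma, $\bar u$ would increase to a positive steady state with the same symmetry. In one variable this is impossible by strict concavity, and in the radial case by Lemma \ref{bump}. So $u$ is of type I, and its blow-up limits are independent of $x$ by Proposition \ref{rigid}.

Assume (H6), and let $z=z_1$. By \eqref{Pup}, $z\ge cu^p$. Taking $g=h=(T-t)/(2C)$ in \eqref{jensen}, we get for $t$ near $T$
\begin{equation}\label{zbound}
c\,e^{\tau\Delta}u^p(t)\le e^{\tau\Delta}z(t)\le C(T-t)^{-1}\tau^{-\alpha},\qquad 0<\tau\le(T-t)/2 .
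\end{equation}
In case (i) of Lemma \ref{limits}, the choice $t=t_n$, $\tau=\lambda_n$ gives $e^\Delta u_n^p(\cdot,0)\le C\lambda_n/(T-t_n)\to0$. This contradicts $\bar u(0,0)>0$, so $u$ is of type I. By (R), the coefficients of $P$ are then bounded at the scale $T-t$. For $\tau=(T-t)/2$, \eqref{zbound} bounds the averages of $z(t)$ on balls of radius $\sqrt{T-t}$. The local $L^1$--$L^\infty$ estimate for linear equations gives $z\le C(T-t)^{-p\alpha}$. We rescale $z$ as in \eqref{resc}, with the factor $\lambda_n^{p\alpha}$, and see that every blow-up limit satisfies \eqref{hypz}.
\end{proof}

\subsection{Proof of the technical results}\label{subtech}

\begin{proof}[Proof of Proposition \ref{rigid}]
By the strong maximum principle and uniqueness, we may assume $u>0$. By (R) and scaling, $|\nabla u|\le C|t|^{-\beta}$ and $|\partial_tu|+|D^2u|\le C|t|^{-p\alpha}$. Given points $(x_n,t_n)\in\Omega$, a subsequence of
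\[
|t_n|^\alpha u(x_n+|t_n|^{1/2}x,|t_n|t),\qquad |t_n|^{p\alpha}z(x_n+|t_n|^{1/2}x,|t_n|t)
\]
converges in $C^{2,1}_{loc}(Q)$ to a pair $(\bar u,\bar z)$ with the same upper bounds, and $\bar u(0,-1)\ge\kappa/2$.

We first check the last assertion. Let $z=\partial_tu\ge0$. If the lower bound in \eqref{hypz} failed, some limit would have $\partial_t\bar u(0,-1)=0$. By the strong maximum principle $\bar u$ would be stationary for $t\le-1$, hence zero, a contradiction.

\emph{Step 1: A maximum principle outside $\Omega$.} Let $h\le C|t|^{-p\alpha}$ be continuous, with $Ph\le0$ in the weak sense and $h\le0$ in $\Omega$. Then $h\le0$ in $Q$. Indeed, outside $\Omega$ we have $pu^{p-1}<\nu/|t|$, where $\nu=2^{1-p}p\alpha<p\alpha$. So for each $\eps>0$ the function $\eps|t|^{-\nu}$ is a supersolution there. It exceeds $h$ in $\Omega$ and for $t$ close to $-\infty$, hence everywhere.

\emph{Step 2: Convexity.} Fix a unit vector $e$, and put $u_\pm=u(\cdot\pm\eta e,\cdot)$ and $d=u_++u_--2u$. By the convexity of $|\cdot|^q$,
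\[
Pd\ge u_+^p+u_-^p-2u^p-pu^{p-1}d .
\]
Dividing by $\eta^2$ and letting $\eta\to0$, we obtain in the weak sense
\begin{equation}\label{uee}
P(\partial_e^2u)\ge p(p-1)u^{p-2}(\partial_eu)^2 .
\end{equation}
Let $\sigma\ge0$ be the smallest number such that $\partial_e^2u+\sigma z\ge0$ in $\Omega$. It is finite by \eqref{hypz}, and by Step 1 this inequality holds in all of $Q$.

Suppose that $\sigma>0$. Take $(x_n,t_n)\in\Omega$ along which $\partial_e^2u/z\to-\sigma$, and pass to the limit as above. The function $\partial_e^2\bar u+\sigma\bar z$ is a nonnegative supersolution which vanishes at $(0,-1)$, so it vanishes for $t\le-1$. By \eqref{uee} for $\bar u$, we get $\partial_e\bar u=0$ for $t\le-1$. Hence $\bar z(0,-1)=0$, which contradicts \eqref{hypz}.

Thus $\sigma=0$ for every $e$. So $u(\cdot,t)$ is convex and bounded, hence constant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{liyau}]
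We may assume $u>0$. By (R), the coefficients of $P_0$ are bounded. In each case we introduce a function $Z$ such that $Z\le0$ implies the result, and we prove that
\begin{equation}\label{ricc}
P_0Z\le C\frac{|\nabla Z|^2}Z-cZ^\nu\quad\text{where }Z>0,\qquad\text{for some }\nu>1 .
\end{equation}

\emph{Step 1: The case (H3).} Let $f=\log u$, $X=|\nabla f|^2$, $H=u^{p-1}$ and $G=\mu u^{q-1}|\nabla f|^q$, so that $\partial_tf=\Delta f+X+G+H$. With $P_1=P_0-2\nabla f\cdot\nabla$ and $V=(p-1)H+(q-1)G$, differentiation gives
\[
P_1\partial_tf=V\partial_tf,\qquad P_1X=2VX-2|D^2f|^2,\qquad P_1H=VH-pH\big((p-1)X+(q-1)G\big).
\]
For $\frac12\le\theta<1$ and $\sigma=(2\theta-1)/p$, set
\[
Z=\theta X+\sigma H-\partial_tf,\qquad Y=Z+(1-\theta)X,\qquad Y_1=(1-\sigma)H+G .
\]
Then $-\Delta f=Y+Y_1$. Where $Z>0$, we get
\[
P_1Z\le(p-1)HY+(q-1)G(Z+\theta X)-2\theta|D^2f|^2\le k\,YY_1-\frac{2\theta}N(Y+Y_1)^2,
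\]
with $k=\max\big(\frac{p-1}{1-\sigma},\frac{\theta(q-1)}{1-\theta}\big)$. We have $k<8\theta/N$ for $\theta=\frac12$ if $N(p-1)<4$. We also have it for $\theta=\frac34$ if $N(p-1)<6-3/p$, since $6-3/p<2(p+1)$. Then $P_1Z\le-c(Z+X)^2$. As $2\sqrt X|\nabla Z|\le cXZ+C|\nabla Z|^2/Z$, this gives \eqref{ricc} with $\nu=2$.

\emph{Step 2: The case (H4).} Let $g=\mu|\nabla u|^q$, $Z=\frac12g-\partial_tu$ and $S=-\Delta u=Z+\frac12g+u^p$. Where $\nabla u\ne0$,
\[
P_0g\le qpu^{p-1}g-\mu q(q-1)|\nabla u|^{q-2}|D^2u|^2,\qquad \mu|\nabla u|^{q-2}=\mu^{1+1/p}g^{-1/p}.
\]
If also $Z>0$, then $g\le2S$, $u^p\le S$ and $Z+\frac{q-1}2g\le S$. Hence
\[
P_0Z\le pu^{p-1}\Big(Z+\frac{q-1}2g\Big)-\frac{q(q-1)}{2N}\mu^{1+\frac1p}g^{-\frac1p}S^2\le\Big[p-\frac{q(q-1)}N\Big(\frac\mu2\Big)^{1+\frac1p}\Big]S^{2-\frac1p}.
\]
The bracket is negative exactly when $\mu>\mu_1$. This gives \eqref{ricc} with $\nu=2-1/p$, at the points where $\nabla u\ne0$.

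This restriction is harmless. Suppose that a smooth $\psi$ touches $Z$ from above at a point $(\bar x,\bar t)$ where $Z>0$ and $\nabla u=0$. Then $g(\cdot,\bar t)$ is bounded by the $C^2$ function $2(\psi+\partial_tu)$, which is nonnegative and vanishes at $\bar x$. So $g=O(|x-\bar x|^2)$. As $q<2$, this forces $D^2u(\bar x,\bar t)=0$, which contradicts $S>0$.

\emph{Step 3: Conclusion.} Suppose that $Z(x_0,t_0)>0$. For $r\ge1$, let $\eta=1-r^{-2}(|x-x_0|^2+|t-t_0|^2)$ and $j=2/(\nu-1)$. Let $\lambda\ge Z(x_0,t_0)$ be the maximum of $Z\eta^j$ on $\{\eta\ge0,\ t\le t_0\}$. At a maximum point, $\psi=\lambda\eta^{-j}$ touches $Z$ from above, and \eqref{ricc} gives
\[
c\lambda^\nu\eta^{-j-2}\le-P_0\psi+C|\nabla\psi|^2/\psi\le C\lambda r^{-1}\eta^{-j-2}.
\]
This is false for large $r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sturm}]
Shifting the origin of time, we may assume that $u_0$ is positive and $C^2$, with $u_0,|\nabla u_0|\le M$. We use the steady states $U=U_{r_1,A}$ of Lemma \ref{bump}, each on its domain of positivity. This domain is an interval if $N=1$ (and then $r=x$). For $N\ge2$ it is a ball if $r_1=0$ and an annulus if $r_1>0$.

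Choose $K>M$ with $c_0K^{p+1}>M^{p+1}+M^2$, and let $A\ge K$. By \eqref{steep}, $|U'|>M$ at each zero of $U-u_0$. So $U-u_0$ has exactly one zero on each monotone branch of $U$. The difference $U-u$ solves a linear parabolic equation with bounded coefficients, and it is negative on the boundary of the domain. By Sturm's theorem \cite{Ma,CP}, its number of sign changes in $r$ does not increase with time. Hence
\begin{equation}\label{signs}
U-u(t)\text{ changes sign at most once in the case of a ball, and at most twice otherwise.}
\end{equation}

Let $u(r_0,t_0)=h\ge K$. We claim that some $U_{r_1,A}$ has the same value and slope as $u(\cdot,t_0)$ at $r_0$. If $N=1$ or $\partial_ru(r_0,t_0)\ge0$, we solve \eqref{ode} from $r_0$ in the direction in which $U$ increases. There $U''\le-h^p$, so we reach a critical point.

Let $N\ge2$ and $\partial_ru(r_0,t_0)<0$. Consider the slopes at $r_0$ of the $U_{r_1,A}$ with $r_1>0$ and $U_{r_1,A}(r_0)=h$. They form an open set, because $U''(r_1)<0$, and this set contains $0$. Let $\sigma^*\in[-\infty,0)$ be the left end of the component of $0$. If $\partial_ru(r_0,t_0)>\sigma^*$, we are done. Otherwise $\sigma^*$ is finite. As the slope decreases to $\sigma^*$, we have $r_1\le r_0$, and $A\ge h$ stays bounded by \eqref{steep}. In the limit we find $U=U_{r_1,A}$ with $U(r_0)=h$ and $U'(r_0)=\sigma^*$, and necessarily $r_1=0$. If $\partial_ru(r_0,t_0)<\sigma^*$, then $U-u(t_0)$ takes the signs $-,+,-$ in this order, contrary to \eqref{signs}. This proves the claim.

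Let $U$ be given by the claim, and suppose that $\partial_tu(r_0,t_0)<0$. At that point $\Delta(U-u)=\partial_t(U-u)>0$. So, slightly before $t_0$, the function $U-u$ is negative at $r_0$ and positive at nearby points on each side (on one side if $r_0$ is the center of the ball). It then changes sign at least twice in the case of a ball, and at least four times otherwise. This contradicts \eqref{signs}.
\end{proof}

\section{Classification of the profiles}\label{secclass}

In this section and the next, $u$ is any solution of ODE type with nonconstant data. By (R) and interpolation, there is a nonincreasing function $\eps(s)\to0$, which we call a \emph{modulus} of $u$, such that
\[
\|\nabla w(s)\|_\infty+\|\Delta w(s)\|_\infty\le\eps(s).
\]

\subsection{A toolbox for the proof}

Let $W_x(s)=w_x(0,s)=(T-t)^\alpha u(x,t)$. By \eqref{eqw}, uniformly in $x$,
\begin{equation}\label{eqW}
W_x'=W_x^p-\alpha W_x+O(\eps(s)).
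\end{equation}
The first lemma is a version of a criterion of Giga and Kohn \cite{GK}.

\begin{lem}[No blow-up under some threshold]\label{thresh}
Let $0<\theta<\kappa$, and let $s_1$ be large, depending on $\theta$ and on the modulus.
\begin{itemize}
\item[(i)] $W_x(s_1)\le\kappa+\theta$ for all $x$. If $W_x(s_1)\le\theta$, then $W_x\le\theta$ on $[s_1,\infty)$ and $W_x\to0$.
\item[(ii)] If $W_x(s_1)\le\kappa/8$, then $u(x',t)\le Ce^{\alpha s_1}$ for $|x'-x|\le\frac12e^{-s_1/2}$ and $T-e^{-s_1}\le t<T$.
\end{itemize}
In particular, \eqref{rate} holds, and $W_a\to\kappa$ at each blow-up point $a$, at a rate which depends only on the modulus.
\end{lem}

\begin{proof}
Item (i) follows from \eqref{eqW}: if $W_x(s_1)>\kappa+\theta$, then $W_x$ would blow up at a finite value of $s$.

For (ii), let $\tilde u$ be the rescaling \eqref{resc} about $(x,T)$ with $\lambda=e^{-s_1}$. Since $\eps(s_1)\le\kappa/8$, item (i) gives $\tilde u\le\frac\kappa4|t|^{-\alpha}$ for $|\xi|\le1$, $-1\le t<0$. Let
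\[
\bar u=\frac\kappa2D^{-\alpha},\qquad D=|t|+\delta(1-|\xi|^2)^2 .
\]
Since $|\nabla D|^2\le16\delta D$ and $|\Delta D|\le C\delta$, we have
\[
\partial_t\bar u-\Delta\bar u-\mu|\nabla\bar u|^q-\bar u^p\ge\Big[\frac{\kappa\alpha}2(1-2^{1-p})-C\delta^{q/2}\Big]D^{-\alpha-1}\ge0
\]
for small $\delta$. Also $\tilde u\le\bar u$ on the parabolic boundary if $\delta$ is small. So $\tilde u\le\bar u$, which is bounded for $|\xi|\le\frac12$.

By (i) and (ii), a blow-up point satisfies $W_a(s_1)>\theta$. As $\theta<\kappa$ is arbitrary, the last assertion follows.
\end{proof}

We recall some standard facts on Gaussian spaces. We have $\||y|h\|\le C\|h\|_1$ and $\|D^2h\|\le\|\cA h\|$. Moreover,
\begin{equation}\label{semi}
\|e^{\tau\cL}h\|_1\le C(1+\tau^{-1/2})e^{(1-j/2)\tau}\|h\|\qquad\text{if }\pi_mh=0\text{ for }m<j .
\end{equation}
Since $e^\Delta h(\eta)=\int h(y+\eta)\rho(y)dy$, we also have
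\begin{equation}\label{shift}
\sup_{|\eta|\le1}|e^\Delta h(\eta)|\le C\|h\|,\qquad e^\Delta h=h^*\ \text{ for }h\in E_m,
\end{equation}
where $h^*$ is the homogeneous part of degree $m$ of $h$.

At a blow-up point, $|v|\le|W_a-\kappa|+\eps(s)|y|$. Therefore
\begin{equation}\label{small}
\|vh\|+\big\||\nabla v|^{q-1}\nabla h\big\|\le o(1)\|h\|_1\qquad\text{for all }h\in H^1_\rho,
\end{equation}
where $o(1)$ depends only on the modulus. So the next lemma applies to $v$, and also to the bounded solutions of the linearization of \eqref{eqw} around $w_a$.

\begin{lem}[The Dirichlet quotient]\label{freq}
Let $\partial_sh=\cL h+r$ on $[s_0,\infty)$, with $h(s_0)\ne0$ and $\|r\|\le\eps_1(s)\|h\|_1$, where $\eps_1$ is bounded and tends to $0$. Then $h(s)\neq0$ for all $s\ge s_0$. The quantities $\Lambda=\|\nabla h\|^2/\|h\|^2$ and $D=\|(\cA+\Lambda)h\|/\|h\|$ satisfy
\begin{equation}\label{Lam}
\Lambda'\le-D^2+\frac{\|r\|^2}{\|h\|^2}\le-D^2+\eps_1^2(1+\Lambda),\qquad\big|(\log\|h\|)'-1+\Lambda\big|\le\eps_1\sqrt{1+\Lambda}.
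\end{equation}
\begin{itemize}
\item[(i)] For each positive $l\notin\frac12\N$, there is a time, depending only on $l$ and $\eps_1$, after which the inequality $\Lambda<l$ is preserved. Moreover, $\Lambda$ tends to $\infty$ or to $m/2$ for some $m\in\N$.
\item[(ii)] If $|\Lambda-m/2|\le\delta^2$ and $\eps_1\le\delta\le\frac14$ on $[s-1,s]$, then $\|h-\pi_mh\|_1\le C_m\delta\|h\|$ at time $s$.
\end{itemize}
\end{lem}

\begin{proof}
Since $(\cA+\Lambda)h\perp h$, we have $\Lambda'=-2D^2-2\langle(\cA+\Lambda)h,r\rangle/\|h\|^2$. This and the energy identity give \eqref{Lam} as long as $h\ne0$. Then $\Lambda$ and $\log\|h\|$ stay bounded on bounded intervals, so $h$ cannot vanish. Item (i) follows from $D\ge\operatorname{dist}(\Lambda,\frac12\N)$.

In (ii), $\int_{s-1}^sD^2\le C\delta^2$ by \eqref{Lam}. So $h^\perp=h-\pi_mh$ satisfies $\|h^\perp\|\le C\delta\|h\|$ at some time in $[s-1,s]$. The values of $\|h\|$ on this interval are comparable, so Duhamel's formula gives the same bound at time $s$. Finally, $\|\nabla h^\perp\|^2=(\Lambda-\frac m2)\|h\|^2+\frac m2\|h^\perp\|^2$.
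\end{proof}

\begin{lem}[Delayed regularization]\label{delay}
Let $I_x(s)=\|v_x(s)\|_1$. There are $L$ and $C$ such that, for all $x\in\R^N$, $\tau\ge0$ and large $s$,
\[
I_x(s+\tau)\le Ce^{C\tau}I_x(s),\qquad\|v_x(s)\|_{W^{1,4}_\rho}+|v_x(0,s)|+|\nabla v_x(0,s)|\le CI_x(s-L).
\]
Consequently, the remainder $R_x$ in \eqref{eqv} satisfies $\|R_x(s)\|\le CI_x(s-L)^q$, and
\begin{equation}\label{center}
I_x(s)\le CI_a(s-L)\qquad\text{if }|x-a|\le e^{-s/2}.
\end{equation}
\end{lem}

\begin{proof}
Each of the functions $\phi=v_x$, $\partial_iv_x$ is bounded and satisfies $|\partial_s\phi-\cA\phi|\le C(|\phi|+|\nabla\phi|)$. By Young's inequality, $\psi=|\phi|^{3/2}$ satisfies $\partial_s\psi-\cA\psi\le C\psi$ where it is positive. So $\psi(s+\tau)\le e^{C\tau}e^{\tau\cA}\psi(s)$. The operator $e^{\tau\cA}$ is a contraction in $L^{4/3}_\rho$. For $\tau=L$ large, it maps $L^{4/3}_\rho$ into $L^{8/3}_\rho$ by hypercontractivity \cite{Ne}, and $e^{L\cA}\psi(0)\le C\int\psi\rho$ by Mehler's formula. This proves the first two estimates. The consequences follow from $|R_x|\le C(|v_x|^q+|\nabla v_x|^q)$, and from $\|h(\cdot+\eta)\|\le C\|h\|_{L^4_\rho}$ for $|\eta|\le1$.
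\end{proof}

\subsection{Inner expansion}

\begin{prop}[Behavior in $H^1_\rho$]\label{inner}
At a blow-up point $a$, we have $v_a(s)=-\omega(s)(h+o(1))$ in $H^1_\rho$, where one of the following holds:
\begin{itemize}
\item[(i)] $\omega(s)=s^{-2\beta}$ and, after a rotation, $h=\gamma_k\sum_{i=1}^k(y_i^2-2)$ with $1\le k\le N$;
\item[(ii)] $\omega(s)=e^{(1-m/2)s}$ and $h\in E_m\setminus\{0\}$, with $m\ge3$.
\end{itemize}
\end{prop}

\begin{proof}
Since $u_0$ is not constant, $v=v_a$ is nonzero at some time, and Lemma \ref{freq} applies to it.

\emph{Step 1: The quotient $\Lambda$ is bounded.} Suppose that $\Lambda\to\infty$. By \eqref{Lam}, $\Lambda=e^{o(s)}$ and $I_a(s)=O(e^{-Ks})$ for every $K$. Let $|y|\le e^{s/4}$ and $x=a+ye^{-s/2}$. Using \eqref{center} at time $s/2$, we get from Lemma \ref{delay}
\[
|v(y,s)|+|\nabla v(y,s)|\le Ce^{Cs}I_a(s/2-L)\le Ce^{-s}.
\]
Hence $|v|+|\nabla v|^{q-1}\le Ce^{-cs}(1+|y|)$ for all $y$. It follows that
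\[
\|R\|\le Ce^{-cs}(\|v\|+\|\cA v\|)\le Ce^{-cs}(1+\Lambda+D)\|v\| .
\]
By \eqref{Lam}, $\Lambda'\le Ce^{-2cs}(1+\Lambda)^2$ for large $s$. The right-hand side is integrable, a contradiction.

So $\Lambda\to m/2$ and $(\log\|v\|)'\to1-m/2$. Since $v\to0$, we have $m\ge2$. By Lemmas \ref{freq} and \ref{delay},
\[
\|v-\pi_mv\|_1=o(\|v\|),\qquad\|R\|\le C\|v\|^q .
\]
If $m\ge3$, then $k(s)=e^{(m/2-1)s}\pi_mv$ satisfies $\|k'\|\le C\|v\|^{q-1}\|k\|$, and $\|v\|^{q-1}$ is integrable. So $k$ has a nonzero limit, and (ii) holds. From now on $m=2$.

\emph{Step 2: The equation for the null mode.} Let $v^\perp=v-\pi_2v$. We have $B'=-\frac12\int R\,D^2\rho\,dy$ and
\[
\big|R-\mu|2By|^q\big|\le C\big(v^2+|By|^{q-1}|\nabla v^\perp|+|\nabla v^\perp|^q\big).
\]
By H\"older's inequality, for $0\le\delta\le1$,
\begin{equation}\label{eqB}
\|v^\perp\|_1\le\delta|B|\quad\Longrightarrow\quad|B'+\cF(B)|\le C(\delta+|B|^{2-q})|B|^q .
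\end{equation}
Since $(\log\|v\|)'\to0$, we have $\|v(s')\|\le Ce^{|s-s'|/8}\|v(s)\|$. We write Duhamel's formula from $+\infty$ for $\pi_0v$ and $\pi_1v$, and from a fixed time for the modes $m\ge3$. With \eqref{semi}, this gives $\|v^\perp\|_1\le C\|v\|^q\le C|B|^q$. Hence
\[
B'=-\cF(B)+O(|B|^{q+\nu})\qquad\text{for some }\nu>0 .
\]
Integrate this on $[s,\infty)$, and recall that $\cF(B)\ge0$ and $\tr\cF(B)\asymp|B|^q$. We find $|B(s)|\asymp\int_s^\infty|B|^q$, hence $|B(s)|\asymp s^{-2\beta}$. We also find $B(s)\ge-Cs^{-2\beta-\nu}$ in the sense of matrices.

\emph{Step 3: Convergence.} Let $\sigma=\log s$ and $\tilde B=s^{2\beta}B$. Then $|\tilde B|\asymp1$, $\tilde B\ge-Ce^{-\nu\sigma}$, and
\begin{equation}\label{eqBt}
\partial_\sigma\tilde B=2\beta\tilde B-\cF(\tilde B)+O(e^{-\nu\sigma}).
\end{equation}
Let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues of $\tilde B$. They are Lipschitz functions of $\sigma$. In \eqref{Phi}, equal eigenvalues give equal diagonal entries. So Weyl's inequality yields, almost everywhere,
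\[
\partial_\sigma\lambda_i=-\lambda_i\partial_i\Psi(\lambda)+O(e^{-\nu\sigma}),\qquad\partial_\sigma\Psi(\lambda)=-\sum_i|\lambda_i|(\partial_i\Psi(\lambda))^2+O(e^{-\nu\sigma}).
\]
The last sum is therefore integrable. It is uniformly continuous, so it tends to $0$. Every limit point of $\lambda$ is thus a nonzero, nonnegative, ordered solution of \eqref{equil}. By Section \ref{secform}, there are only $N$ such points. Since the limit set is connected, $\lambda\to(\gamma_k,\dots,\gamma_k,0,\dots,0)$ for some $k$.

For large $\sigma$, the spectral projector of $\tilde B$ on its first $k$ eigenvalues is a smooth function of $\tilde B$, with bounded differential. This differential vanishes on the matrices which commute with $\tilde B$, such as $2\beta\tilde B-\cF(\tilde B)$. By \eqref{eqBt}, the derivative of the projector is $O(e^{-\nu\sigma})$, so the projector converges. Hence $\tilde B$ converges, and (i) holds.
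\end{proof}

\subsection{Outer expansion}

Let $\omega$ and $h$ be as in Proposition \ref{inner}, and set $\Theta=(p-1)^2h^*/\kappa$. In case (i), $\Theta=b_k(y_1^2+\dots+y_k^2)$. For $x\ne a$ near $a$, write
\begin{equation}\label{tau}
x=a+\eta e^{-s_0/2}\ \text{ with }|\eta|=1,\qquad\tau=\tau(s)=\omega(s_0)e^{s-s_0}.
\end{equation}

\begin{prop}[Behavior at nearby points]\label{outer}
We have $\Theta\ge0$. For each $K>0$,
\[
\sup\big\{|W_x(s)-(p-1+\Theta(\eta)\tau)^{-\alpha}|:\ s\ge s_0,\ \tau\le K\big\}\to0\quad\text{as }x\to a .
\]
\end{prop}

\begin{proof}
By \eqref{center}, $I_x(s)\le C_1\tau(s)$ on $[s_0-L,s_0]$. By \eqref{semi} and Lemma \ref{delay}, for $s\ge s_0$,
\[
\|v_x(s)-e^{(s-s_0)\cL}v_x(s_0)\|_1\le C\int_{s_0}^s\big(1+(s-s')^{-1/2}\big)e^{s-s'}I_x(s'-L)^qds'.
\]
As long as $I_x\le2C_1\tau$, the right-hand side is at most $C\tau^q$. Since $e^{(s-s_0)\cL}$ has norm $e^{s-s_0}$ in $H^1_\rho$, both bounds persist while $\tau\le\tau_0$, for some $\tau_0>0$ independent of $x$.

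By \eqref{shift}, $\int v_x(s_0)\rho=e^\Delta v_a(\eta,s_0)=-\omega(s_0)(h^*(\eta)+o(1))$. Also $W_x-\kappa=\int v_x\rho+O(\eps(s))$. Therefore, as $x\to a$,
\begin{equation}\label{match}
W_x(s)=\kappa-h^*(\eta)\tau+O(\tau^q)+o(1)\qquad\text{for }s\ge s_0,\ \tau\le\tau_0 .
\end{equation}
Now let $x\to a$ along a sequence such that $\eta\to\eta_0$, and view $W_x$ as a function of $\tau$. By \eqref{eqW}, a subsequence converges locally uniformly in $(0,\infty)$ to a bounded solution of $\tau\,dW/d\tau=W^p-\alpha W$. The positive solutions of this equation are the functions $(p-1+c\tau)^{-\alpha}$. By \eqref{match}, $c=\Theta(\eta_0)$, and $c\ge0$ since the limit is bounded. Together with \eqref{match}, which covers small $\tau$, this proves the result.
\end{proof}

We have $W_x(s)=w_a(y,s)$ for $y=\eta e^{(s-s_0)/2}$, and then $\tau=\omega(s-2\log|y|)\,|y|^2$. In case (i), $\tau=(1+o(1))|y|^2s^{-2\beta}$ for $1\le|y|\le Ks^\beta$. In case (ii), $\tau=|y|^me^{(1-m/2)s}$, and $s_0\ge2s/m-C$ when $\tau$ is bounded. In both cases $w_a\to\kappa$ for $|y|\le1$. So Proposition \ref{outer} gives the alternative (i)--(ii) of Theorem \ref{th2}. The degree $m$ is even because $\Theta\ge0$ and $\Theta\ne0$.

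\section{Single point blow-up and final profile}\label{secsing}

The following statement completes the proof of Theorem \ref{th2}.

\begin{prop}[The case $k=N$]\label{final}
Let $u$ be of ODE type, and assume that case {\rm(i)} holds at $a$ with $k=N$. Then $a$ is an isolated blow-up point, and \eqref{TZ2} holds. If moreover $u$ is bounded outside each neighborhood of $a$, then $u$ has the Tayachi--Zaag profile at $a$.
\end{prop}

\begin{proof}
Here $\Theta(\eta)=b_N$. Given $0<\theta\le\kappa/8$, choose $K$ with $(p-1+b_NK)^{-\alpha}<\theta/2$. By Proposition \ref{outer} and Lemma \ref{thresh}(i), there is $r_\theta>0$ such that
\begin{equation}\label{tail}
W_x(s)\le\theta\qquad\text{if }0<|x-a|\le r_\theta\text{ and }\tau\ge K .
\end{equation}
By Lemma \ref{thresh}(ii), these $x$ are not blow-up points. By (R), $u(t)$ has a limit $u^*$ in $C^1_{loc}$ outside the blow-up set.

Let $\lambda=\omega(s_0)e^{-s_0}=|x-a|^2(2|\log|x-a||)^{-2\beta}$, so that $\tau=\lambda/(T-t)$. Consider
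\[
U_x(\xi,t')=\lambda^\alpha u(x+\sqrt\lambda\,\xi,\ T+\lambda t').
\]
By Proposition \ref{outer}, $U_x(0,t')\to((p-1)|t'|+b_N)^{-\alpha}$ as $x\to a$, for each $t'<0$. By \eqref{tail} and Lemma \ref{thresh}(ii), the $U_x$ are uniformly bounded in a fixed cylinder with top center $(0,0)$. By (R), $\partial_{t'}U_x(0,t')$ is uniformly bounded near $t'=0$. Hence $\lambda^\alpha u^*(x)\to b_N^{-\alpha}$, which is \eqref{TZ2}.

It remains to prove \eqref{TZ1}. The gradients of both terms tend to $0$ uniformly. The difference of the two terms tends to $0$ uniformly for $|y|^2\le Ks^{2\beta}$, by case (i). For larger $|y|$, the profile is less than $\theta$. So is $w_a$: we use \eqref{tail} if $|x-a|\le r_\theta$, noting that $\tau\ge|y|^2s^{-2\beta}$, and the boundedness of $u$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
By Proposition \ref{odetype}, $u$ is of ODE type. It stays radial and nonincreasing, so the origin is a blow-up point. The function $h$ of Proposition \ref{inner} is then radial, nondecreasing and nonconstant. Hence
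\[
\int h\,(|y|^2-2N)\rho\,dy=2\int y\cdot\nabla h\,\rho\,dy>0 .
\]
So $h\in E_2$, and $k=N$ by symmetry. By Proposition \ref{final}, the origin is an isolated blow-up point. By monotonicity, $u$ is bounded outside each neighborhood of the origin, and the same proposition concludes the proof.
\end{proof}

\section{Genericity and stability}\label{secgen}

We now prove Theorem \ref{th3}. Note first that if $u_0\in\cX$ and $u$ is of ODE type, then $u$ is bounded for large $|x|$, by Lemma \ref{thresh}(ii). So there is at least one blow-up point. By Proposition \ref{final},
\begin{equation}\label{crit}
u_0\in\cS\iff u\text{ is of ODE type and has a single blow-up point, at which }k=N .
\end{equation}
For the direct implication, observe that \eqref{TZ1} implies ODE type and excludes all the other profiles.

\subsection{Density}

Let $\hat u_0\in\cX$ with $T(\hat u_0)<\infty$. Adding a small Gaussian, we may assume $\hat u_0>0$. Let $\mathcal H=\R\oplus H^n(\R^N)$ with $n>1+N/2$. This Hilbert space is an algebra embedded in $W^{1,\infty}$.

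We use the density theorem of proximal analysis \cite[Chapter 1, Theorem 3.1]{CLSW}. It states that if $F:\mathcal H\to(-\infty,+\infty]$ is lower semicontinuous and $F(0)<\infty$, then there are points $g_0$ arbitrarily close to $0$, with $F(g_0)<\infty$, at which $F$ is locally touched from below by a function $g\mapsto F(g_0)+\ell(g-g_0)-C\|g-g_0\|_{\mathcal H}^2$, with $\ell$ linear and continuous.

We apply it to $F(g)=T((1+g)\hat u_0)$, extended by $+\infty$ outside a small closed ball. We obtain positive data $u_0=(1+g_0)\hat u_0\in\cX$, arbitrarily close to $\hat u_0$, such that $T=T(u_0)<\infty$ and, for another linear form $\ell$,
\begin{equation}\label{prox}
T((1+g)u_0)\ge T+\ell(g)-C\|g\|_{\mathcal H}^2\qquad\text{for all small }g\in\mathcal H .
\end{equation}
So the density of $\cS$ reduces to the following statement.

\begin{prop}[A sufficient condition for the profile]\label{proxprop}
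If $u_0\in\cX$ is positive and satisfies \eqref{prox}, with $T<\infty$, then $u_0\in\cS$.
\end{prop}

\begin{proof}
Taking $g$ constant in \eqref{prox}, we get (H6). So $u$ is of ODE type. Let $a$ be a blow-up point. By Proposition \ref{inner}, $\|v_a(s)\|\le Cs^{-2\beta}$. For $g\in\ker\ell$, the function $\zeta(y,s)=(T-t)^\alpha z_g(a+y\sqrt{T-t},t)$ solves
\begin{equation}\label{eqzeta}
\partial_s\zeta=\cL\zeta+r,\qquad r=p(w_a^{p-1}-\kappa^{p-1})\zeta+\mu q|\nabla v_a|^{q-2}\nabla v_a\cdot\nabla\zeta .
\end{equation}
By \eqref{small}, Lemma \ref{freq} applies to $\zeta$ when $\zeta\ne0$, with $\eps_1$ independent of $g$ and $a$.

\emph{Step 1: The solutions $\zeta$ grow slowly.} For small $\theta>0$, we apply \eqref{jensen} to $\pm\theta\sqrt{T-t}\,g$. By \eqref{prox}, we may take $\tau=(1-C\theta^2)(T-t)$, where $C$ depends on $g$. In similarity variables, and after applying $e^{C\theta^2\Delta}$, this reads
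\[
e^\Delta\big(w_a\pm\theta e^{-s/2}\zeta\big)\le\kappa+C\theta^2 .
\]
We choose $\theta=s^{-\beta}$ and use \eqref{shift}. This gives
\begin{equation}\label{slow}
\sup_{|\eta|\le1}|e^\Delta\zeta(\eta,s)|\le C_g\,e^{s/2}s^{-\beta}.
\end{equation}
The quotient $\Lambda$ of $\zeta$ cannot tend to $0$. Indeed, Lemma \ref{freq} would then give $|e^\Delta\zeta(0,s)|\sim\|\zeta\|=e^{(1+o(1))s}$. So, by Lemma \ref{freq}(i), for each small $\delta>0$ there is $s_\delta$, independent of $g$ and $a$, such that
\begin{equation}\label{cone}
\|\nabla\zeta(s)\|^2\ge\Big(\frac12-\delta^2\Big)\|\zeta(s)\|^2\qquad\text{for }s\ge s_\delta .
\end{equation}

\emph{Step 2: There are many such solutions.} Let $0<t_1<T$. We claim that $\{z_g(t_1):g\in C_c^\infty\}$ is dense in $H^1(\R^N)$. Let $\phi_1\in H^{-1}$ annihilate this set, and let $\phi$ solve the adjoint equation $P^*\phi=0$ on $[0,t_1]$ with $\phi(t_1)=\phi_1$. Since $u_0$ is positive and Lipschitz, the functions $gu_0$ are dense in $H^1$, so $\phi(0)=0$. The coefficients of $P$ are bounded on $[0,t_1]$, so
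\[
\|\partial_t\phi+\Delta\phi\|_{H^{-1}}\le C\|\phi\|_{L^2}.
\]
The computation \eqref{Lam} can be repeated in the Hilbert space $H^{-1}$, with $\Delta$ in place of $\cA$ and with time reversed. It shows that a nonzero $\phi$ never vanishes (see \cite{Gh}). Hence $\phi_1=0$, as claimed.

Consequently, the closure of $\{z_g(t_1):\ g\in C_c^\infty\cap\ker\ell\}$ has codimension at most one in $H^1$. The same is true in $H^1_\rho$ for the corresponding functions $\zeta(s_1)$, where $s_1=-\log(T-t_1)$.

\emph{Step 3: There is only one blow-up point.} Suppose that $a\ne a'$ are blow-up points. Let $\chi$ and $\chi'$ be cut-off functions with disjoint supports, equal to $1$ near $a$ and near $a'$ respectively. By Step 2, the above closure contains a nonzero function $c\chi+c'\chi'$, say with $|c|\ge|c'|$. In the similarity variables centered at $a$, its Dirichlet quotient is arbitrarily small if $t_1$ is close to $T$. This contradicts \eqref{cone}, which passes to the closure.

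\emph{Step 4: We have $k=N$.} Suppose not. In case (ii) we set $k=0$ and $\gamma_0=0$. With $\bar y=(y_1,\dots,y_k,0,\dots,0)$, Proposition \ref{inner} gives $s^{2\beta}\nabla v_a\to-2\gamma_k\bar y$ in $L^2_\rho$. The map $\xi\mapsto|\xi|^{q-2}\xi$ is H\"older continuous of order $q-1$, so
\begin{equation}\label{drift}
s\,|\nabla v_a|^{q-2}\nabla v_a\to-(2\gamma_k)^{q-1}|\bar y|^{q-2}\bar y\qquad\text{in }L^{2/(q-1)}_\rho ,
\end{equation}
the limit being $0$ if $k=0$. Note that $2/(q-1)>2$.

Fix a small $\delta$, and then a large $s_1$. Below, $C$ does not depend on $\delta$, $s_1$ or $g$. By Step 2, the closure of the functions $\zeta(s_1)$ contains a nonzero combination of $y_N$ and $1$. By \eqref{cone}, we may take it of the form $y_N+c$ with $|c|\le C\delta$. Its quotient is at most $\frac12$. Choose $g\in\ker\ell$ such that $\|\zeta(s_1)-y_N\|_1\le C\delta$ and $\Lambda(s_1)<\frac12+\delta^2$. By Lemma \ref{freq} and \eqref{cone}, $|\Lambda-\frac12|\le\delta^2$ for $s\ge s_1$, and
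\begin{equation}\label{dom}
\|\zeta-\pi_1\zeta\|_1\le C\delta\|\zeta\|\qquad\text{for }s\ge s_1+1 .
\end{equation}
Write $\pi_1\zeta=e^{s/2}\xi(s)\cdot y$, so that $\xi'=\frac12e^{-s/2}\int r\,y\,\rho\,dy$. Since $\eps_1\le\delta$, the direction of $\xi(s_1+1)$ is within $C\delta$ of the $y_N$-axis.

Let $s\ge s_1+1$. The first term of $r$ in \eqref{eqzeta} contributes $O(s^{-2\beta}|\xi|)$ to $\xi'$, and $2\beta>1$. For the second term we use \eqref{drift}, \eqref{dom} and \eqref{gammak}. We obtain
\[
s\,\xi'=-2\beta\,\bar\xi+O(\delta|\xi|),\qquad\bar\xi=(\xi_1,\dots,\xi_k,0,\dots,0).
\]
For small $\delta$, the cone $|\bar\xi|\le|\xi-\bar\xi|$ is therefore invariant, and $|\xi(s)|\ge c\,s^{-C\delta}$ for some $c>0$. On the other hand, \eqref{slow} at $\eta=\xi/|\xi|$, together with \eqref{shift} and \eqref{dom}, gives $|\xi(s)|\le2C_gs^{-\beta}$. This is a contradiction if $C\delta<\beta$. By \eqref{crit}, the proof is complete.
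\end{proof}

\subsection{Openness}

Let $\hat u_0\in\cS$, with solution $\hat u$, blow-up time $\hat T$ and blow-up point $\hat a$. Let $u_n$ now denote the solutions with data $u_{0,n}\to\hat u_0$ in $\cX$, and $T_n$ their existence times. We show that $u_{0,n}\in\cS$ for large $n$.

\emph{Step 1: The $u_n$ are of ODE type, with a common modulus.} For a solution $u$, set
\[
M(t)=\|u(t)\|_\infty,\qquad d(t)=M(t)^{-p}\big(\|\Delta u(t)\|_\infty+\mu\|\nabla u(t)\|_\infty^q\big).
\]
Then $|\partial_tu-u^p|\le dM^p$, and so $|M'-M^p|\le dM^p$ almost everywhere. Let $d_0=2^{-1-p-p\alpha}$. Since $\hat u$ is of ODE type, there is $t_0>0$ such that $\hat d\le d_0/2$ on $[t_0,\hat T)$.

Consider any sequence of solutions and of times $t_j$, with $\liminf t_j>t_0$, such that $d_j\le d_0$ on $[t_0,t_j]$ and $M_j(t_j)\to\infty$. We claim that $d_j(t_j)\to0$. To see this, rescale about $(x_j,t_j)$, with arbitrary $x_j$ and with $\lambda_j=M_j(t_j)^{1-p}$. Since $M_j'\ge\frac12M_j^p$, the rescaled suprema are at most $(1+\frac{p-1}2|t|)^{-\alpha}\le2^\alpha\kappa|t|^{-\alpha}$ for $t\le0$. By (R), a subsequence converges, up to $t=0$, to a solution $\bar u$. In the set $\Omega$ associated with $\bar u$,
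\[
\partial_t\bar u\ge\kappa^p(2^{-p}-2^{p\alpha}d_0)|t|^{-p\alpha}=2^{-p-1}\kappa^p|t|^{-p\alpha}.
\]
By Proposition \ref{rigid}, $\bar u$ is independent of $x$. The claim follows.

By continuous dependence, $d_n<d_0$ on any compact subset of $[t_0,\hat T)$ for large $n$. Suppose that $d_n$ reaches $d_0$ at a first time $t_n>t_0$, for infinitely many $n$. Then $\liminf t_n\ge\hat T$, and $M_n(t_n)\to\infty$ because $M_n$ increases on $[t_0,t_n]$. This contradicts the claim. So $d_n<d_0$ on $[t_0,T_n)$ for large $n$.

Now $M_n'\ge\frac12M_n^p$ gives $T_n<\infty$ and $M_n(t)\le2^\alpha\kappa(T_n-t)^{-\alpha}$ on $[t_0,T_n)$. With the lower semicontinuity of $T$, this gives $T_n\to\hat T$. Using the claim again, we find that $d_n(T_n-\tau)\to0$ as $\tau\to0$, uniformly for large $n$. This provides a common modulus.

\emph{Step 2: We have $k=N$ at every blow-up point.} Let $a_n$ be a blow-up point of $u_n$, and let $v_n$ be the corresponding solution of \eqref{eqv}. Given $r>0$, we have $\hat W_x(s)\le\kappa/16$ for $|x-\hat a|\ge r$, if $s$ is fixed and large. By continuous dependence and Lemma \ref{thresh}(ii), $|a_n-\hat a|<r$ for large $n$. So $a_n\to\hat a$, and $v_n(s)\to\hat v(s)$ in $H^1_\rho$ for each fixed $s$.

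Fix a small $\delta$, then a large $s_1$, and let $n$ be large. The quotient of $v_n$ satisfies $\Lambda_n(s_1)<1+\delta^2$, and its limit is at least $1$ by Proposition \ref{inner}. By Lemma \ref{freq}, $|\Lambda_n-1|\le\delta^2$ for $s\ge s_1$, and
\begin{equation}\label{dom2}
\|v_n-\pi_2v_n\|_1\le C\delta\|v_n\|\qquad\text{for }s\ge s_1+1 .
\end{equation}
By Lemma \ref{thresh}, $\|v_n(s)\|\to0$ uniformly in $n$. So, by \eqref{eqB}, the matrix $B$ of $v_n$ satisfies $|B'+\cF(B)|\le C\delta|B|^q$ for $s\ge s_1+1$.

At time $s_1+1$, the eigenvalues of $B$ satisfy $\lambda_N>\frac34\lambda_1>0$, since this is true for $\hat v$. The function $\Phi$ is strictly convex and symmetric, so $\partial_1\Phi>\partial_N\Phi$ when $\lambda_1>\lambda_N$. Hence, at almost every time at which $\frac12\le\lambda_N/\lambda_1\le\frac34$,
\[
\Big(\log\frac{\lambda_N}{\lambda_1}\Big)'=\partial_1\Phi(\lambda)-\partial_N\Phi(\lambda)+O(\delta|B|^{q-1})\ge(c-C\delta)|B|^{q-1}>0 .
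\]
Since $B$ never vanishes, $\lambda_N\ge\frac12\lambda_1>0$ for all $s\ge s_1+1$. Thus $k=N$.

\emph{Step 3: The blow-up point is unique.} Suppose that $u_n$ has two blow-up points $a_n\ne a_n'$ for infinitely many $n$, with corresponding functions $v_n$ and $\tilde v_n$. Both points tend to $\hat a$. So the time $s_n$ at which $\eta=(a_n'-a_n)e^{s_n/2}$ has length $1$ tends to infinity. We may assume that $\|\tilde v_n\|\le\|v_n\|$ at that time. Then \eqref{shift}, \eqref{dom2} and Step 2 give
\[
C\delta\|v_n\|\ge\Big|\int\tilde v_n\rho\,dy\Big|=|e^\Delta v_n(\eta)|\ge\eta\cdot B\eta-C\delta\|v_n\|\ge(c-C\delta)\|v_n\| .
\]
This is false for small $\delta$. By \eqref{crit}, $u_{0,n}\in\cS$ for large $n$, and Theorem \ref{th3} is proved. \qed

\appendix

\section{A technical result on radial steady states}

For $r_1\ge0$ and $A>0$, let $U=U_{r_1,A}$ solve
\begin{equation}\label{ode}
U''+\frac{N-1}rU'+\mu|U'|^q+U_+^p=0,\qquad U(r_1)=A,\quad U'(r_1)=0 .
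\end{equation}
If $N=1$, we let $r$ and $r_1$ range over $\R$, and $U$ is even about $r_1$. For $r_1=0$, the next lemma contains the known nonexistence of radial ground states (see \cite{BGV}).

\begin{lem}[Shape of the steady states]\label{bump}
Let $(N-2)p\le N+2$. Then $U$ decreases from $A$ to $0$ on a bounded interval $[r_1,r_+]$. If $N\ge2$ and $r_1>0$, it increases from $0$ to $A$ on an interval $[r_-,r_1]$ with $r_->0$. On these intervals,
\begin{equation}\label{steep}
U^{p+1}+U'^2\ge c_0A^{p+1},\qquad c_0=c_0(N,p,\mu)>0 .
\end{equation}
\end{lem}

\begin{proof}
By scaling, let $A=1$. While $U>0$, the function $r^{N-1}U'$ is strictly decreasing, so $U$ is monotone on each side of $r_1$. The slope cannot blow up there at a positive radius, because $|(\log(1+U'^2))'|\le C(1+|U'|)$ locally.

Let $N\ge2$ and $r_1>0$. To the left of $r_1$ and away from it, $U'\ge cr^{1-N}$, so $U$ vanishes at some $r_->0$. On $[r_-,r_1]$, the function $\frac12U'^2+\frac1{p+1}U^{p+1}$ is nonincreasing, which gives \eqref{steep} there.

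Suppose that $U>0$ on $[r_1,\infty)$, and put $\sigma=-U'$. As $r^{N-1}\sigma$ increases, we must have $N\ge3$ and $r\sigma\le(N-2)U$. Let $g=\mu\sigma^q$, $F=g+U^p$, $k=\frac N{N-2}$, $p_S=\frac{N+2}{N-2}$, and
\[
\Pi=r^NFU+kr^N\sigma^2-Nr^{N-1}\sigma U .
\]
Using $(r^{N-1}\sigma)'=r^{N-1}F$, we find $\Pi'=r^N(F'U+p_SF\sigma)$, that is,
\[
\Pi'=\mu q\sigma^{q-1}\Pi+qr^{N-1}gU+r^N\sigma\big[(p_S-p)U^p+(p_S-qk)g\big].
\]
Since $p\le p_S$, we have $qk\le p_S$. Also $\Pi(r_1)\ge0$. So $\Pi$ is positive and increasing for $r>r_1$. Moreover,
\[
(U^{-k}\sigma/r)'=U^{-k-1}r^{-N-1}\Pi>0 .
\]
For large $r$ this gives $(U^{1-k})'\ge cr$. Hence $U\le Cr^{2-N}$, and then $r^{N-1}\sigma\le C$. It follows that $r^N\sigma^2\to0$, so $r^NFU\ge c$ for large $r$. Thus $(r^{N-1}\sigma)'\ge cr^{N-3}$, which contradicts the bound on $r^{N-1}\sigma$. So $r_+<\infty$.

Finally,
\[
\sigma(r_1+\tau)=\int_0^\tau\Big(\frac{r_1+\tau'}{r_1+\tau}\Big)^{N-1}F(r_1+\tau')\,d\tau' .
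\]
The kernel is bounded by $1$ and continuous in $r_1\in[0,\infty]$, the value $r_1=\infty$ corresponding to $N=1$. By Gronwall's lemma, $U(r_1+\cdot)$ depends continuously on $r_1\in[0,\infty]$ in $C^1$, up to and slightly beyond its zero. Each of these solutions vanishes with a nonzero slope. So \eqref{steep} holds on $[r_1,r_+]$ by compactness.
\end{proof}

\end{document}
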